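\documentclass{amsart}

\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{C}\mathbf{P}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\UU}{\mathrm{U}}
\newcommand{\Gr}{\mathrm{Gr}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}

\begin{document}
\parindent0em
\setlength\parskip{.1cm}
\title[The non-integrable Dvoretzky problem]{Stratified bundles and the non-integrable Dvoretzky problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The non-integrable Dvoretzky problem asks whether every continuous family of norms on the $n$-planes of a high dimensional Euclidean space has an almost Euclidean member. This is true for $n=2$, and Burago, Ivanov and Tabachnikov gave counterexamples for odd $n\geq 3$ and for $n=4$.

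We show that it is false for every $n\geq 3$, and by almost the largest margin that John's theorem allows: every vector bundle of rank $n$ carries a family of norms whose members all have distance at least $\frac18\sqrt{n/\log n}$ from Euclidean space. The construction comes from a stratified bundle over an orbit space which has a section with vanishing Euler number.
\end{abstract}
\maketitle

\section{Introduction}
In this paper we study how far from Euclidean the fibres of a normed vector bundle can be. A \emph{field of norms} on a real vector bundle is a continuous function on the total space which is a norm on each fibre. For a finite dimensional normed space $X$ let $d(X)\geq 1$ be its Banach--Mazur distance from the Euclidean space of the same dimension. The number we want to estimate is
\[
 \delta_n\;=\;\lim_{N\to\infty}\;\sup_{\|\cdot\|}\;\min_{L\in\Gr_n(\R^N)} d(L,\|\cdot\|_L),
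\]
where the supremum runs over all fields of norms on the tautological bundle over the Grassmannian $\Gr_n(\R^N)$. The limit exists because the supremum is non-increasing in $N$, and John's theorem \cite{john} gives $1\leq\delta_n\leq\sqrt n$. If we only admit fields which are restrictions of a single norm on $\R^N$, the limit is $1$ by Dvoretzky's theorem \cite{dvoret}. It is natural to ask whether this has a purely topological reason, that is, whether $\delta_n=1$.

For $n=2$ the answer is yes, by an Euler class argument which goes back to Gromov, see Milman \cite{milman}. Burago, Ivanov and Tabachnikov \cite{buivta} studied the question in general under the name \emph{non-integrable Dvoretzky theorem}, and they found counterexamples for odd $n\geq 3$ and for $n=4$. As far as we know, the even dimensions $n\geq 6$ have remained open, and no lower bound for $\delta_n$ tending to infinity was known. The related conjecture of Gromov and Milman on polynomials was proved by Dol'nikov and Karasev \cite{dolkar}, but their proof uses that the polynomial is defined on all of $\R^N$.

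Our main theorem settles the problem in all dimensions, and it determines $\delta_n$ up to a factor of order $\sqrt{\log n}$.

\begin{theorem}\label{main_theorem}
We have $\delta_n=1$ if and only if $n\leq 2$. For $n\geq 3$,
\[
 \frac18\sqrt{\frac{n}{\log n}}\;\leq\;\delta_n\;\leq\;\sqrt{\lceil n/2\rceil}.
\]
\end{theorem}

The lower bounds hold for all vector bundles, including the universal one, and they extend to subspaces of the fibres.

\begin{theorem}\label{thm_fields}
For every $n\geq 3$ there is $\varepsilon_n>0$ with the following property. Every real vector bundle of rank $n$ over a paracompact Hausdorff space has a field of norms such that each fibre $X$ satisfies $d(X)\geq 1+\varepsilon_n$, and each non-zero subspace $Y$ of each fibre satisfies
\[
 d(Y)\;\geq\;\frac18\sqrt{\frac{\dim Y}{\log n}}.
\]
\end{theorem}

Milman and Schechtman \cite{milsch} showed that there is a constant $C$ such that for $C\log n\leq m\leq n/2$ every $n$-dimensional normed space has an $m$-dimensional subspace $Y$ with $d(Y)\leq C\sqrt{m/\log(1+n/m)}$. So Theorem \ref{thm_fields} is optimal up to a constant factor for $C\log n\leq \dim Y\leq\sqrt n$. In this range, being free to choose the fibre is of no more use than being handed a single normed space.

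One step of our argument has a parallel in the work of Sch\"utz on linkage spaces \cite{schuet}. He treats $X\times_GU\to X/G$, for a non-free action on $X$ and a representation $U$, as a stratified bundle. Its Euler class obstructs non-zero stratified sections, and he identifies this class from the zero set of an explicit section. We make a similar computation for $X$ the unit sphere of $U$, with a section that vanishes along a submanifold of Euler characteristic $1$. This produces a stratified section with Euler number $0$, and one such section removes all obstructions over all Grassmannians. The Euler class of \cite{schuet} lives in intersection homology. We only need a relative Euler class in top degree, which is an integer, so intersection homology itself will not appear.

Several ingredients are classical. Equivariant maps of degree zero and their telescopes were used by Conner and Montgomery \cite{conmon}, Hsiang and Hsiang \cite{hsihsi} and Oliver \cite{oliver} to construct actions without fixed points, and killing obstructions with such a map is the method of \cite{buivta}. The equation $\chi(G/N(T))=1$ is exploited in the transfer of Becker and Gottlieb \cite{becgot}, and finite dimensional acyclic complexes with small isotropy groups occur in the work of Jackowski, McClure and Oliver \cite{jamcol}. The main new step is Lemma \ref{lem_cover}, a polynomial bound for the number of local sections needed for a bundle whose fibre has Euler characteristic $1$. It is proved by repeating the Euler number argument on one stratum after another.

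We do not know whether the factor $\sqrt{\log n}$ in Theorem \ref{main_theorem} can be removed.

\section{Basic properties of norms and splittings}
\label{sec_basic}
All base spaces are paracompact Hausdorff, all groups are compact Lie groups acting on the left, and all representations are orthogonal and finite dimensional. We write $|x|$ for a Euclidean norm, $S(U)$ for the unit sphere of $U$, and $P_A$ for the orthogonal projection onto a subspace $A$. If $P\to B$ is a principal $G$-bundle, sections of $P\times_GX=(P\times X)/G$ correspond to equivariant maps $P\to X$.

Recall that $d(X)$ is the least $D$ for which $X$ has a Euclidean norm with $\|x\|\leq |x|\leq D\|x\|$. If two norms satisfy $(1-\varepsilon)u\leq v\leq(1+\varepsilon)u$ with $0<\varepsilon<1$, then
\begin{equation}\label{eqn_cont}
 d(v)\;\leq\;\frac{1+\varepsilon}{1-\varepsilon}\,d(u).
\end{equation}
In particular $d$ is continuous.

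\begin{definition}
A \emph{splitting} of $\R^n$ is an unordered set $\sigma$ consisting of $\lfloor n/2\rfloor$ mutually orthogonal planes and, if $n$ is odd, the line orthogonal to all of them. The elements of $\sigma$ are called its \emph{blocks}. We write $\mathcal{S}_n$ for the space of splittings.
\end{definition}

Let $T=\SO(2)^{\lfloor n/2\rfloor}$ be the standard maximal torus of $\OO(n)$. Its normalizer $N(T)$ is the stabilizer of the standard splitting, so $\mathcal{S}_n=\OO(n)/N(T)$ is a closed manifold.

Let $W_n$ be the space of quartic forms on $\R^n$ with mean value zero on the unit sphere, equipped with the $L^2$ inner product. For $n\geq 3$ we have
\begin{equation}\label{eqn_dim}
 \dim W_n\;<\;\binom{n+3}{4}\;\leq\;\frac{n^4}{24}\cdot\frac43\cdot\frac53\cdot 2\;<\;\frac{n^4}{5}.
\end{equation}

\begin{lemma}\label{lem_splittings}
Let $n\geq 3$. Then $\mathcal{S}_n$ has positive dimension, $\chi(\mathcal{S}_n)=1$, and there is an $\OO(n)$-equivariant embedding $\mathcal{S}_n\to S(W_n)$.
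\end{lemma}

\begin{proof}
Since $N(T)$ contains a reflection, $\SO(n)$ acts transitively on $\mathcal{S}_n$. Hence $\SO(n)/T\to\mathcal{S}_n$ is a covering whose degree is the order of the Weyl group of $\SO(n)$. This order equals $\chi(\SO(n)/T)$ by Hopf and Samelson \cite{hopsam}, so $\chi(\mathcal{S}_n)=1$. The dimension is positive because $\SO(n)\neq T$.

For $\sigma\in\mathcal{S}_n$ let
\[
 q_\sigma(x)\;=\;\sum_{A\in\sigma}|P_Ax|^4.
\]
On the unit sphere $q_\sigma\leq 1$, with equality exactly on the union of the blocks. So $q_\sigma$ determines $\sigma$, and as there are at least two blocks, $q_\sigma$ is not constant on the sphere. Its mean value $c$ does not depend on $\sigma$. Normalizing $q_\sigma-c|x|^4$ therefore gives an equivariant injection of $\mathcal{S}_n$ onto an orbit in $S(W_n)$.
\end{proof}

For $n=2$ there is only one splitting and $q_\sigma=|x|^4$. This is where the planar case differs.

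Given $\sigma_1,\ldots,\sigma_k\in\mathcal{S}_n$ and $t_1,\ldots,t_k\in[0,1]$ with $\max_i t_i=1$, we obtain a norm on $\R^n$ by
\begin{equation}\label{eqn_norm}
 \|x\|\;=\;\max_{1\leq i\leq k}\;\max_{A\in\sigma_i}\;t_i\,|P_Ax|.
\end{equation}
The second part of the next lemma is the standard estimate for polytopes with few facets, compare \cite[Lecture 2]{ball}.

\begin{lemma}\label{lem_far}
Let $n\geq 3$, $k\geq 1$, and let $X$ be $\R^n$ with a norm of the form (\ref{eqn_norm}).
\begin{enumerate}
 \item We have $d(X)\geq 1+\varepsilon$, where $\varepsilon>0$ depends only on $n$ and $k$.
 \item Every subspace $Y\subset X$ of dimension $m\geq 1$ satisfies
 \[
  d(Y)^2\;\geq\;\frac{m}{4\log(2kn)}.
 \]
\end{enumerate}
\end{lemma}

\begin{proof}
The dual unit ball is the convex hull of finitely many discs of dimension at most $2$, so its extreme points lie in a finite union of planes. As $n\geq 3$, it is not an ellipsoid, and $d(X)>1$. The parameters $\sigma_i$, $t_i$ range over a compact space, so (1) follows from the continuity of $d$.

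For (2), choose an orthonormal basis in each block of each $\sigma_i$, and take the functionals $t_i\langle e,\cdot\rangle$ for the basis vectors $e$ belonging to $\sigma_i$. This gives $kn$ functionals $\phi_j$ with
\[
 \max_j|\phi_j(x)|\;\leq\;\|x\|\;\leq\;\sqrt2\,\max_j|\phi_j(x)|.
\]
Let $D=d(Y)$, and let $|\cdot|_Y$ be a Euclidean norm on $Y$ with $\|y\|\leq|y|_Y\leq D\|y\|$. Each $\phi_j$ has norm at most $1$ with respect to $|\cdot|_Y$, and every $y$ with $|y|_Y=1$ satisfies $|\phi_j(y)|\geq r$ for some $j$, where $r=1/(\sqrt2D)$. Hence the unit sphere of $|\cdot|_Y$ is covered by $2kn$ caps of the form $\{y\,|\,\langle y,a\rangle_Y\geq r\}$ with $|a|_Y=1$. Such a cap has normalized measure at most $e^{-mr^2/2}$ by \cite[Lm.2.2]{ball}. Therefore $1\leq 2kn\,e^{-m/(4D^2)}$, which is the claim.
\end{proof}

In the other direction, symmetry keeps a norm close to a Euclidean one.

\begin{lemma}\label{lem_near}
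Let $\R^n=A_1\oplus\cdots\oplus A_h$ be an orthogonal decomposition, and let $u$ be a norm such that $u(x)$ depends only on $|P_{A_1}x|,\ldots,|P_{A_h}x|$. Then $d(u)\leq\sqrt h$. In particular, every $T$-invariant norm has $d(u)\leq\sqrt{\lceil n/2\rceil}$.
\end{lemma}

\begin{proof}
Pick unit vectors $e_i\in A_i$ and let $v(y)=u(\sum y_ie_i)$ for $y\in\R^h$. This norm is invariant under sign changes of the coordinates, and hence so is the ellipsoid of minimal volume containing its unit ball. By John's theorem there are $a_i>0$ with
\[
 \sum a_iy_i^2\;\leq\;v(y)^2\;\leq\;h\sum a_iy_i^2.
\]
Substituting $y_i=|P_{A_i}x|$ gives $d(u)\leq\sqrt h$. A $T$-invariant norm is also invariant under $-1$, so it has the required form for the blocks of the standard splitting.
\end{proof}

\section{Stratified bundles over orbit spaces}
\label{sec_bundles}
Let $X$ be a smooth $G$-manifold and $U$ a representation. The projection
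\[
 X\times_GU\longrightarrow X/G
\]
has the fibre $U/G_x$ over the orbit of $x$. It is a stratified bundle in the sense of Baues and Ferrario \cite{baufer}, as explained in \cite[\S 3]{schuet}. By a \emph{stratified section} we mean a section $[x]\mapsto[x,\psi(x)]$ with $\psi\colon X\to U$ equivariant, and we denote it by $\psi$ as well.

Now let $X=S(U)$ with $\dim U\geq 2$. The bundle extends over the orbit space of the unit disc, and a nowhere zero stratified section $\psi$ over $S(U)/G$ is a boundary condition for this extension.

\begin{definition}
The \emph{Euler number} $e(\psi)$ is the Euler class of the trivial bundle with fibre $U$ over the unit disc of $U$, taken relative to $\psi$ and evaluated on the fundamental class. Equivalently, it is the degree of $\psi/|\psi|\colon S(U)\to S(U)$.
\end{definition}

The tautological section $\psi(y)=y$ has Euler number $1$. We change this number by deforming the section so that it passes through zero along a prescribed submanifold.

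\begin{proposition}\label{prop_euler}
Let $M\subset S(U)$ be an invariant closed submanifold. Then $S(U)\times_GU\to S(U)/G$ has a nowhere zero stratified section $\psi$ with
\[
 e(\psi)\;=\;1-\chi(M).
\]
\end{proposition}

\begin{proof}
Let $V$ be an invariant open neighborhood of $M$ in $S(U)$ on which the nearest point projection $\pi\colon V\to M$ is defined and smooth. It is equivariant, and both $y$ and $\pi(y)$ are orthogonal to $T_{\pi(y)}M$. Choose an invariant smooth function $\beta\colon S(U)\to[0,1]$ with support in $V$ which is equal to $1$ near $M$. On the shell $1\leq|z|\leq 3$ in $U$ define an equivariant map to $U$ by
\[
 \Psi(z)\;=\;y-(3-|z|)\,\beta(y)\,\pi(y),\qquad y=z/|z|.
\]
If $\Psi(z)=0$, then the unit vector $y$ is a positive multiple of the unit vector $\pi(y)$, so $y\in M$ and $|z|=2$. Hence the zero set of $\Psi$ is $2M$. On the outer sphere $\Psi(z)=z/|z|$, and on the inner sphere $\Psi$ is the nowhere zero section
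\[
 \psi(y)\;=\;y-2\beta(y)\pi(y).
\]
It follows that $1-e(\psi)$ is the sum of the indices of the zeros of any perturbation of $\Psi$ which has isolated zeros and is unchanged on the boundary. The perturbation need not be equivariant.

Let $x\in M$, and decompose $U=T_xM\oplus\nu_x\oplus\R x$, where $\nu_x$ is the normal space of $M$ in $S(U)$. The derivative of $\Psi$ at $2x$ is
\[
 0\oplus\tfrac12\,\mathrm{id}\oplus\mathrm{id}.
\]
Choose a tangent vector field $\eta$ on $M$ with non-degenerate zeros, and a smooth function $\kappa\geq 0$ which equals $1$ near $2M$ and is supported in $\{z\,|\,1<|z|<3,\ y\in V\}$. Consider $\Psi(z)+\kappa(z)\eta(\pi(y))$. The two summands are orthogonal, so the zeros are the points $2x$ with $\eta(x)=0$. At such a point the derivative is $\frac12d\eta_x\oplus\frac12\mathrm{id}\oplus\mathrm{id}$, so the index is that of $\eta$ at $x$. By the Poincar\'e--Hopf theorem the indices add up to $\chi(M)$.
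\end{proof}

A stratified section with Euler number $0$ gives sections of ordinary vector bundles over spaces of any dimension.

\begin{proposition}\label{prop_sections}
Assume that $S(U)$ contains an invariant closed submanifold $M$ with $\dim M>0$ and $\chi(M)=1$, and let $P\to B$ be a principal $G$-bundle.
\begin{enumerate}
 \item If $B$ is a finite dimensional CW complex, then $P\times_GU$ has a nowhere zero section.
 \item For arbitrary $B$, the bundle $P\times_G(U\oplus U)$ has a nowhere zero section.
\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition \ref{prop_euler} there is an equivariant map $f\colon S(U)\to S(U)$ of degree $0$. If we forget the action, $f$ is null-homotopic.

For (1), let $s$ be a section of $P\times_GS(U)$ over the $j$-skeleton. As $f$ is equivariant, $f\circ s$ is again a section. After trivializing the bundle over a $(j+1)$-cell, the restriction of $f\circ s$ to the boundary of the cell is a map $S^j\to S(U)$ which factors through $f$. It therefore extends over the cell. Starting on the $0$-skeleton, we reach $B$ after finitely many steps.

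For (2), let $\Theta$ be the mapping telescope of $f$. It is formed from the cylinders $S(U)\times[0,1]\times\{i\}$, $i\geq 0$, by identifying $(x,1,i)$ with $(f(x),0,i+1)$. This is a locally compact $G$-space, and it is contractible since $f$ is null-homotopic. A fibre bundle with contractible fibre over a paracompact Hausdorff space has a section \cite{dold}, so there is an equivariant map $P\to\Theta$. We compose it with the equivariant map $\Theta\to(U\oplus U)-\{0\}$ given by
\[
 (x,t,i)\longmapsto\left\{\begin{array}{ll}((1-t)x,\;tf(x))& i\mbox{ even},\\ (tf(x),\;(1-t)x)& i\mbox{ odd}.\end{array}\right. \qedhere
\]
\end{proof}

The theorem of Dol'nikov and Karasev \cite{dolkar} says that a form of degree $2r$ in sufficiently many variables restricts to a multiple of $|x|^{2r}$ on some $n$-plane. We can already see that the non-integrable version of this fails.

\begin{corollary}
Let $n\geq 3$, $r\geq 2$ and $N\geq n$. There is a continuous family of forms of degree $2r$ on the $n$-planes of $\R^N$, none of which is a multiple of $|x|^{2r}$.
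\end{corollary}

\begin{proof}
By Lemma \ref{lem_splittings}, Proposition \ref{prop_sections}(1) applies to $U=W_n$ and the orthonormal frame bundle of the tautological bundle. We get a family of non-zero quartic forms with mean value zero, which we multiply by $|x|^{2r-4}$.
\end{proof}

\section{The bounds for $\delta_n$}
\label{sec_bounds}
To write down norms of the form (\ref{eqn_norm}) on a vector bundle, we need a small number of local splittings. The next lemma provides them.

\begin{lemma}\label{lem_cover}
Let $W$ be a representation of $G$ of dimension $w$, and let $M\subset S(W)$ be an invariant closed submanifold with $\dim M>0$ and $\chi(M)=1$. For every principal $G$-bundle $P\to B$, the base can be covered by
\[
 k\;=\;2w^2(w+1)+1
\]
open sets, over each of which $P\times_GM$ has a section.
\end{lemma}

\begin{remark}
The point is that $k$ does not depend on $B$. The proof is given in Section \ref{sec_cover}. A single application of Proposition \ref{prop_sections} would not be enough for our purposes. Indeed, $S(W_n)$ contains forms which are invariant under $\OO(n-1)\times\OO(1)$, and by Lemma \ref{lem_near} any norm assigned equivariantly to such a form has $d\leq\sqrt2$. We have to go on reducing the isotropy groups until each of them preserves a splitting.
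\end{remark}

\begin{proof}[Proof of Theorem \ref{thm_fields}]
Choose a Euclidean metric on the bundle, and let $P\to B$ be the principal $\OO(n)$-bundle of orthonormal frames. By Lemma \ref{lem_splittings} we can apply Lemma \ref{lem_cover} to $\mathcal{S}_n\subset S(W_n)$. We obtain an open cover $B_1,\ldots,B_k$ of $B$, and for $b\in B_i$ a splitting $\sigma_i(b)$ of the fibre over $b$ which depends continuously on $b$. With $w=\dim W_n$, the estimate (\ref{eqn_dim}) gives
\[
 k\;\leq\;3w^3\;\leq\;\tfrac12\,n^{12}.
\]
Let $\rho_1,\ldots,\rho_k$ be a partition of unity with the support of $\rho_i$ contained in $B_i$, and put $t_i=\rho_i/\max_j\rho_j$. For $x$ in the fibre over $b$ define
\[
 \|x\|_b\;=\;\max_{i\,:\,b\in B_i}\;\max_{A\in\sigma_i(b)}\;t_i(b)\,|P_Ax|.
\]
The $i$-th term extends continuously by zero, so this is a field of norms, and every fibre is isometric to a space as in Lemma \ref{lem_far}. The first part of that lemma gives $\varepsilon_n$. Since $2kn\leq n^{13}$, the second part gives
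\[
 d(Y)^2\;\geq\;\frac{\dim Y}{52\log n}\;\geq\;\frac{\dim Y}{64\log n}
\]
for every non-zero subspace $Y$ of a fibre.
\end{proof}

\begin{remark}
For a complex vector bundle of rank $m\geq 2$ the norms can be chosen to be complex norms, with the same bounds for $n=2m$. We only have to replace $\OO(n)$ by $\UU(m)$, and $\mathcal{S}_n$ by the submanifold of splittings into complex lines. This is the quotient of $\UU(m)$ by the normalizer of its maximal torus, so it also has Euler characteristic $1$.
\end{remark}

For the upper bound we restrict the structure group to $T$, where Euler classes do not vanish. This is the argument for $n=2$ from \cite{milman, buivta}, carried out for a torus of higher rank.

\begin{proposition}\label{prop_upper}
For $n\geq 2$ we have $\delta_n\leq\sqrt{\lceil n/2\rceil}$.
\end{proposition}

\begin{proof}
Let $\mathcal{L}$ be the set of norms $u$ on $\R^n$ with $|x|\leq u(x)\leq\sqrt n\,|x|$. It is a compact subset of $C(S^{n-1})$. For an arbitrary norm $u$ let $S_u$ be the positive self-adjoint operator which takes the Euclidean ball to the ellipsoid of minimal volume containing the unit ball of $u$. Then $R(u)=u\circ S_u$ lies in $\mathcal{L}$ by John's theorem. It is isometric to $u$, and $R$ is continuous and $\OO(n)$-equivariant, see \cite[\S 2]{agbore}.

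Fix $0<\varepsilon<1$. For $u\in\mathcal{L}$ let $\bar u\in\mathcal{L}$ be the average of $u$ over $T$, and let $\mathcal{L}_\varepsilon\subset\mathcal{L}$ be the compact set on which $\max_{S^{n-1}}|u-\bar u|\geq\varepsilon$. For $x\in S^{n-1}$ and a non-trivial character $\lambda$ of $T$ consider the Fourier coefficient
\[
 c_{x,\lambda}(u)\;=\;\int_Tu(gx)\lambda(g)\,dg.
\]
It is continuous in $u$ and satisfies $c_{x,\lambda}(u\circ h^{-1})=\lambda(h)c_{x,\lambda}(u)$ for $h\in T$. If all these coefficients vanish, then $u=\bar u$. By compactness, finitely many of them have no common zero on $\mathcal{L}_\varepsilon$. They form a $T$-equivariant map $c\colon\mathcal{L}\to U$, where $U$ is a sum of $r$ non-trivial complex characters.

Let $m=\lfloor n/2\rfloor$, and consider the principal $T$-bundle $P=(S^{2r+1})^m$ over $(\CP^r)^m$. For all large $N$ the bundle $P\times_T\R^n$ is a pullback of the tautological bundle over $\Gr_n(\R^N)$. A field of norms on the latter gives an equivariant map from $P$ to the space of norms on $\R^n$, and composing with $c\circ R$ gives a section of $P\times_TU$. The Euler class of this bundle is a product of $r$ non-zero linear forms in
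\[
 H^\ast((\CP^r)^m)\;=\;\Z[z_1,\ldots,z_m]/(z_1^{r+1},\ldots,z_m^{r+1}),
\]
so it is non-zero, and the section vanishes somewhere. The corresponding fibre is isometric to some $u\in\mathcal{L}-\mathcal{L}_\varepsilon$. As $\bar u\geq 1$ on the sphere, we have $(1-\varepsilon)\bar u\leq u\leq(1+\varepsilon)\bar u$. Now (\ref{eqn_cont}) and Lemma \ref{lem_near} give
\[
 \delta_n\;\leq\;\frac{1+\varepsilon}{1-\varepsilon}\sqrt{\lceil n/2\rceil},
\]
and we let $\varepsilon$ tend to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_theorem}]
Clearly $\delta_1=1$. Proposition \ref{prop_upper} gives $\delta_2=1$ and the upper bound. For $n\geq 3$ apply Theorem \ref{thm_fields} to the tautological bundle over $\Gr_n(\R^N)$. The resulting estimates do not depend on $N$, so $\delta_n\geq 1+\varepsilon_n$ and $\delta_n\geq\frac18\sqrt{n/\log n}$.
\end{proof}

\section{Proof of Lemma \ref{lem_cover}}
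\label{sec_cover}
We first describe the plan. We construct an equivariant map from $P$ to a representation of controlled dimension, such that the isotropy group of every point in the image has a fixed point in $M$. The map is built up in $w$ steps. In each step we take the strata on which the isotropy groups have no fixed point in $M$ and the smallest possible fixed subspace in $W$, and we use Proposition \ref{prop_sections} over these strata to enlarge the fixed subspace. At the end the cover is pulled back from the orbit space of the representation.

For a point $x$ in any representation of $G$ let
\[
 F(x)\;=\;W^{G_x}
\]
be the subspace of $W$ fixed by its isotropy group, so that $F(gx)=gF(x)$. Call $x$ \emph{good} if $F(x)\cap M\neq\emptyset$.

\begin{lemma}\label{lem_local}
In any representation of $G$ the following holds.
\begin{enumerate}
 \item The good points form an invariant open set, and each of them has an invariant open neighborhood which maps equivariantly to $M$.
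 \item For each $j$ the set $\{x\,|\,\dim F(x)\leq j\}$ is closed.
 \item On $Z_j=\{x\,|\,\dim F(x)=j\}$ the map $F\colon Z_j\to\Gr_j(W)$ is continuous, and the preimage of each $G$-orbit is open in $Z_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the slice theorem \cite[Ch.II]{bredon}, a point $x$ has an invariant open neighborhood $V$ with an equivariant map $\tau\colon V\to G/G_x$. If $x'\in V$ and $\tau(x')=gG_x$, then $G_{x'}\subset gG_xg^{-1}$, and therefore
\begin{equation}\label{eqn_grow}
 F(x')\;\supset\;gF(x).
\end{equation}
This shows (2) and the openness in (1). If $y\in F(x)\cap M$, then $\tau$ followed by $gG_x\mapsto gy$ is an equivariant map $V\to M$. Finally, if $x$ and $x'$ both lie in $Z_j$, then (\ref{eqn_grow}) is an equality. So on $V\cap Z_j$ the map $F$ is $\tau$ followed by $gG_x\mapsto gF(x)$, which proves (3).
\end{proof}

Let
\[
 E\;=\;W\otimes(\R\oplus W),
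\]
where $G$ acts trivially on $\R$. This representation has dimension $w(w+1)$. The tensor factor allows us to keep a copy of $M$ when we pass to the complement of a fixed subspace.

\begin{lemma}\label{lem_embed}
Let $F_0\subset W$ be a subspace with $F_0\cap M=\emptyset$, and let $K\subset G$ be the subgroup which maps $F_0$ to itself. Then $M$ embeds $K$-equivariantly in the unit sphere of the $K$-invariant subspace
\[
 U\;=\;F_0^\perp\otimes(\R\oplus F_0)\;\subset\;E.
\]
\end{lemma}

\begin{proof}
Write a point of $M$ as $u+v$ with $u\in F_0^\perp$ and $v\in F_0$. Then $u\neq 0$, and we set
\[
 \iota(u+v)\;=\;\frac{u}{|u|}\otimes(|u|,v)\;=\;\left(u,\;\frac{u}{|u|}\otimes v\right)\;\in\;F_0^\perp\oplus(F_0^\perp\otimes F_0).
\]
This map is smooth and $K$-equivariant, and $|\iota(u+v)|^2=|u|^2+|v|^2=1$. We recover $u$ as the first component, and $v$ by contracting the second component with $u/|u|$. So $\iota$ has a smooth left inverse near its image, and it is an embedding.
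\end{proof}

\begin{lemma}\label{lem_induction}
For $j=0,\ldots,w$ there is an equivariant map $s_j\colon P\to E^{2j}$ such that for each $p\in P$ the point $s_j(p)$ is good or $\dim F(s_j(p))\geq j$.
\end{lemma}

\begin{proof}
For $j=0$ take the zero map. Assume that $s_j$ has been constructed, and let
\[
 A\;=\;\{p\in P\,|\,s_j(p)\mbox{ is not good and }\dim F(s_j(p))\leq j\}.
\]
This set is invariant, and it is closed by Lemma \ref{lem_local}. By the induction hypothesis $\dim F(s_j(p))=j$ for $p\in A$. Hence $F\circ s_j\colon A\to\Gr_j(W)$ is continuous and equivariant, and the preimages of the $G$-orbits divide $A$ into open and closed pieces.

Let $A'$ be a non-empty piece, lying over the orbit of a subspace $F_0$. Then $F_0\cap M=\emptyset$, and we take $K$ and $U$ as in Lemma \ref{lem_embed}. The equivariant map $A'\to G/K$ is a reduction of the structure group. That is, if
\[
 A_0\;=\;\{p\in A'\,|\,F(s_j(p))=F_0\},
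\]
then $A_0\to A'/G$ is a principal $K$-bundle, and $A'$ is the $G$-space induced from $A_0$. The base $A'/G$ is closed in $B$ and therefore paracompact. By Lemma \ref{lem_embed} and Proposition \ref{prop_sections}(2), applied to the group $K$, there is a $K$-equivariant map
\[
 A_0\longrightarrow(U\oplus U)-\{0\}\;\subset\;E^2.
\]
It extends uniquely to a $G$-equivariant map $A'\to E^2$. Doing this for all pieces gives a section of the vector bundle $P\times_GE^2$ over the closed set $A/G$. As $B$ is paracompact, the section extends to $B$, and we obtain an equivariant map $t\colon P\to E^2$. Put
\[
 s_{j+1}\;=\;(s_j,t).
\]
The isotropy group $H$ of $s_{j+1}(p)$ is contained in that of $s_j(p)$, so $F(s_{j+1}(p))$ contains $F(s_j(p))$. This proves the claim for $p\notin A$.

For $p\in A$ we may assume by equivariance that $p\in A_0$ for one of the pieces above. Then $H$ acts trivially on $F_0$, so as a representation of $H$ the space $U\oplus U$ is a direct sum of copies of $F_0^\perp$. Since $H$ fixes the non-zero vector $t(p)\in U\oplus U$, it fixes a non-zero vector of $F_0^\perp$. Therefore $\dim F(s_{j+1}(p))\geq j+1$.
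\end{proof}

We can now finish the proof of Lemma \ref{lem_cover}. A point $x$ with $\dim F(x)\geq w$ has $F(x)=W$ and is good. So $s_w$ maps $P$ into the invariant open set $O\subset E^{2w}$ of good points. The orbit space $O/G$ is a separable metric space, and its covering dimension satisfies
\[
 \dim O/G\;\leq\;\dim E^{2w}\;=\;2w^2(w+1)\;=\;k-1,
\]
see \cite[\S 1.7]{palais}. By Lemma \ref{lem_local}(1) it is covered by open sets whose preimages in $O$ map equivariantly to $M$. Every open cover of a metric space of dimension at most $k-1$ has an open refinement which is a union of $k$ families of pairwise disjoint sets \cite{ostran}. Taking the union of each family, we cover $O$ by invariant open sets $O_1,\ldots,O_k$, each of which has an equivariant map to $M$.

The sets $B_i=s_w^{-1}(O_i)/G$ form an open cover of $B$, and the composition $s_w^{-1}(O_i)\to O_i\to M$ is a section of $P\times_GM$ over $B_i$. \qed

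\end{document}
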